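\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{lm}[thry]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[thry]{Remark}
\newtheorem{ex}[thry]{Example}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\O{\mathrm{O}}
\def\SO{\mathrm{SO}}
\def\id{\mathrm{id}}

\begin{document}

\title{Singer's theorem for nets, crystals and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singer's theorem, and its bundle version due to Bazdar and Teleman, deduce global homogeneity from local homogeneity. We prove a counterpart in which only the points of a discrete net are compared, on balls whose radius does not depend on how close these points are to each other.

In particular, a Delone set in $\R^n$ with covering radius $R$ and at most $k$ congruence classes of clusters of radius $CnkR$ is a crystal, where $C$ is a universal constant. The order $nk$ is optimal. For $k=1$ this shows that the regularity radius grows linearly with the dimension, which proves both conjectures of Dolbilin, Garber, Schulte and Senechal in a stronger form.

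Finally we prove a version of Gromov's polynomial growth theorem for graphs which are only locally homogeneous.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Riemannian manifold is locally homogeneous when any two of its points are the centers of isometric balls. The passage from this condition to global symmetry is provided by Singer's theorem:

\begin{thry}\cite{Si}
The universal cover of a complete, connected, locally homogeneous Riemannian manifold is homogeneous.
\end{thry}

Bazdar and Teleman \cite{BT} extended this result to triples $(g,P,A)$, where $g$ is a Riemannian metric, $P$ a principal bundle with compact structure group, and $A$ a connection on $P$. Both theorems compare all pairs of points, so they do not apply to periodic structures, whose symmetry groups are discrete. For such structures the question becomes quantitative: {\it how far must the structure look the same from the points of a discrete set, for this to force global symmetry?}

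\begin{dt}
Let $(M,g)$ be a complete, connected Riemannian manifold. A subset is $R$-dense if every point of $M$ is at distance at most $R$ from it. An $R$-net is a closed, discrete, $R$-dense subset $X\subset M$.

Let $(g,P,A)$ be a triple on $M$, and $x,y\in X$. A $t$-isomorphism from $x$ to $y$ is a pair $(\varphi,\Phi)$ consisting of
\begin{enumerate}
\item a Riemannian isometry $\varphi:B(x,t)\to B(y,t)$ of open balls, with $\varphi(x)=y$ and $\varphi(X\cap B(x,t))=X\cap B(y,t)$;
\item a bundle isomorphism $\Phi$ covering $\varphi$, with $\Phi^*A=A$.
\end{enumerate}
We denote by $N(t)$ the number of $t$-isomorphism classes of points of $X$.
\end{dt}

Our main result is the following. When there is no bundle, one takes $m=0$.

\begin{thry}\label{Main}
There is a universal constant $C$ with the following property. Let $X$ be an $R$-net in a complete, connected Riemannian manifold $(M,g)$ of dimension $n\geq2$, and let $(g,P,A)$ be a triple whose structure group is a closed subgroup $K\subset\mathrm U(m)$. Let $k\geq 1$ be an integer, let $\kappa\geq0$, and put $D=(n+m)kR$. Suppose that
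$$-\kappa^2\leq\sec_g\leq (CD)^{-2}\qquad\text{and}\qquad N\big(CD(1+\kappa D)\big)\leq k .$$
Then, on the universal cover of $M$, the group of automorphisms of the pulled back triple which preserve the pre-image $\tilde X$ of $X$ has at most $k$ orbits in $\tilde X$.
\end{thry}

No bound is assumed on the separation of the points of $X$, on the injectivity radius, or on the curvature of $A$. The upper bound on $\sec_g$ is automatic in non-positive curvature, for instance in hyperbolic space.

The flat case is the basic problem of the local theory of crystals, founded by Delone, Dolbilin, Shtogrin and Galiulin in 1976 \cite{DDSG}. A Delone set of type $(r,R)$ is an $R$-net $X\subset\R^n$ whose points are at mutual distance at least $2r$. Its $\rho$-cluster at $x\in X$ is the pointed set $(X\cap\bar B(x,\rho),x)$. The {\it regularity radius} $\hat\rho_n$ is the least $\rho$ such that congruence of all $\rho$-clusters forces $X$ to be an orbit of a crystallographic group. The earlier results known to us are as follows.
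\begin{enumerate}
\item One has $\hat\rho_2=4R$ and $\hat\rho_3\leq 10R$, see \cite{DGLS}.
\item One has $\hat\rho_n\geq 2nR$ \cite{Ba}.
\item If $\rho>2(n^2+1)\log_2(2R/r+2)\,kR$ and there are at most $k$ classes of $\rho$-clusters, then $X$ is a union of at most $k$ orbits \cite{DLS}.
\end{enumerate}
The last bound tends to infinity as $r\to0$, and we know of no earlier general bound independent of $r$ for $n\geq4$. Dolbilin, Garber, Schulte and Senechal \cite{DGSS} conjectured that $\hat\rho_n=O(n^2\log n)R$ (the Weak Conjecture), and even $\hat\rho_n=O(n\log n)R$ (the Strong Conjecture). They proved the first statement for two special families of sets. Theorem \ref{Main} gives the true order of growth.

\begin{co}\label{Delone}
An $R$-net in $\R^n$ with at most $k$ congruence classes of clusters of radius $CnkR$ is a union of at most $k$ orbits of a crystallographic group. In particular
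$$2nR\leq\hat\rho_n\leq CnR .$$
\end{co}

Example \ref{Sharp} shows that, for every $n\geq 2$ and $k\geq 1$, the factor $Cnk$ cannot be replaced by a number smaller than $(n-1)k$.

One can also ask what remains true without an ambient manifold. By the theorems of Gromov \cite{Gr} and Trofimov \cite{Tr}, a vertex-transitive graph of polynomial growth is quasi-isometric to a nilpotent group. By \cite{BGT,TT}, a polynomial bound at one large scale is enough. We show that transitivity, too, needs to be checked only at that scale.

\begin{thry}\label{Graphs}
For every $d\geq1$ there exists $L_0$ with the following property. Let $X$ be a connected graph whose rooted balls of radius $L$, for some $L\geq L_0$, are pairwise isomorphic and have at most $L^d$ vertices. Then the vertices of $X$ can be partitioned into blocks of diameter at most $\sqrt L$, such that the quotient graph is covered by a vertex-transitive graph of polynomial growth. In particular $X$ has polynomial growth.
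\end{thry}

The closest results are the rigidity theorems of \cite{BE,ST}. There a vertex-transitive model is given in advance, and the radius depends on the model.

\subsection{The chain of stabilizers}

The proofs in \cite{Si,BT} use the decreasing chain formed by the stabilizers of the successive derivatives of the curvature. Homogeneity follows once two consecutive terms have the same Lie algebra, and this happens for reasons of dimension.

In our setting the radius replaces the order of differentiation. Let $S_x(t)$ be the group of isometries of $B(x,t)$ which fix $x$ and preserve $X\cap B(x,t)$. Taking differentials at $x$, we regard it as a subgroup of $\O(T_xM)$, decreasing in $t$. The stabilization criterion remains valid; this is the idea of \cite{DDSG,DLS}. But the groups are now finite, and already $\O(2)$ contains arbitrarily long chains of finite subgroups.

Section \ref{Chain} removes this obstacle in two steps. We first show that the stabilizers contain no small rotations. If they did, these rotations would commute with each other, and then their axes could not contain a net. Commutation is proved by the commutator method of Frobenius, Bieberbach and Zassenhaus, in the Riemannian form used for almost flat manifolds \cite{BK}. We then show that subgroup chains in an orthogonal group without small rotations have length $O(n)$.

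Section \ref{Appl} contains the proofs of Theorem \ref{Main} and Corollary \ref{Delone}. Section \ref{GraphSect} proves Theorem \ref{Graphs}. It combines the stabilizer chain with Gromov's limit argument \cite{Gr} and with Gleason's convolution argument for trapping small subgroups (see \cite{Ta}).

We do not determine the best constant $C$, and we do not claim that the dependence on $\kappa$ is optimal. The proof of Theorem \ref{Graphs} gives no explicit value for $L_0$.

\section{A bound for the stabilizer chain}\label{Chain}

All norms of linear maps are operator norms.

\subsection{The absence of small rotations}

\begin{thry}\label{Gap}
There is a universal constant $C_1$ with the following property. Let $X$ be a closed discrete subset of a complete Riemannian $n$-manifold, let $Y\subset X$ be $r$-dense, and put $u=20nr$. Suppose that $-\kappa^2\leq\sec_g\leq(1000u)^{-2}$. Then there exists $y\in Y$ such that
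$$\|\sigma-\id\|>e^{-C_1(1+\kappa u)}\quad\text{for all }\sigma\in S_y(30u)\setminus\{\id\}.$$
\end{thry}

We rescale so that $u=1$, hence $r=1/(20n)$. Suppose that for every $y\in Y$ there is $\sigma_y\in S_y(30)$ with
$$0<\|d_y\sigma_y-\id\|\leq\theta .$$
We will obtain a contradiction for the value of $\theta$ fixed in (\ref{theta}) below.

Fix $o\in M$, and pull back $g$, $X$, $Y$ by $\exp_o$ to the ball of radius $100$ in $T_oM$. Since $\sec_g\leq10^{-6}$, any two points of this ball are joined within it by a unique geodesic, and this geodesic is minimizing \cite{Jo}. From now on we work in this ball, keeping the same notation. The Rauch and Hessian comparison theorems give, for $x\in B(o,10)$:
\begin{equation}\label{convex}
\begin{gathered}
B(x,50)\text{ is convex, and on this ball}\\
\exp_x^{-1}\text{ is 2-Lipschitz and }\operatorname{Hess}\tfrac12 d(x,\cdot)^2\geq\tfrac12\, g .
\end{gathered}
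\end{equation}
Every point of $B(o,50)$ is still within distance $r$ of $Y$. For $y\in Y_0:=Y\cap B(o,2)$, the rotation $\sigma_y$ lifts, by conjugating its differential with $\exp_y$, to an isometry of $B(y,30)$ which fixes $y$ and preserves $X$.

\begin{re}\label{discrete}
Let $x\in Y_0$. By (\ref{convex}), every unit vector of $T_xM$ is within $2r<1$ of $\exp_x^{-1}(X\cap B(x,2))$, so this set spans $T_xM$. Therefore an isometry defined on $B(x,3)$ which fixes the finite set $X\cap B(x,2)$ pointwise is the identity. It follows that $\sigma_x$ has finite order. It also follows that a sequence of $X$-preserving isometries which converges to the identity on $B(x,3)$ is eventually the identity.
\end{re}

Define the length of a path of orthonormal frames $v(s)$ over a curve $c(s)$ to be $\int(|\dot c|+\|\nabla_s v\|)\,ds$, and denote the associated distance by $d$. This length is preserved by isometries and by the right action of $\O(n)$. For a frame $v:\R^n\to T_xM$ with $x\in B(o,10)$, let $P_w(v)$ be its parallel transport along $s\mapsto\exp_x(s\,v(w))$, $0\leq s\leq 1$. Put
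$$\Psi_v(w,U)=P_w(v)\,U,\qquad w\in\R^n,\ |w|<20,\ U\in\SO(n).$$

\begin{lm}\label{frames}
There is $E=e^{C_0(1+\kappa)}\geq1$, with $C_0$ universal, such that on $\{|w|\leq10\}$ the map $\Psi_v$ is $E$-bi-Lipschitz for the distance $|w-w'|+\|U-U'\|$.
\end{lm}
\begin{proof}
By the Rauch theorem, $d\exp_x$ multiplies lengths by a factor between $\frac12$ and $e^{20\kappa}$. The covariant derivative of $w\mapsto P_w(v)$ in a direction $\xi$ has norm at most $\int_0^1\|R^g(\dot\gamma,J)\|\,ds$. Here $\gamma$ is the radial geodesic and $J$ the corresponding Jacobi field, so $|\dot\gamma|\leq20$ and $|J|\leq e^{20\kappa}|\xi|$. By polarization, $\|R^g(\xi_1,\xi_2)\|\leq c(1+\kappa^2)|\xi_1||\xi_2|$ with $c$ universal. Hence $\Psi_v$ and its inverse multiply lengths of paths by at most $e^{O(1+\kappa)}$.

The length distance of $\SO(n)$ lies between $\|U-U'\|$ and $\frac\pi2\|U-U'\|$. A path which starts over $\{|w|\leq10\}$ and leaves the chart has length at least $10$, whereas $|w-w'|+\|U-U'\|\leq22$. The claim follows.
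\end{proof}

We now fix
\begin{equation}\label{theta}
\theta=\frac1{100E^2},\qquad \eta=5E\theta=\frac1{20E}.
\end{equation}

\begin{lm}\label{commute}
For $x,y\in Y_0$, the rotations $\sigma_x$ and $\sigma_y$ commute on $B(o,10)$.
\end{lm}
\begin{proof}
Put $\sigma=\sigma_x$. Choose a frame $v$ at $x$ and write $\sigma v=va$, so that $\|a-1\|\leq\theta$. For an isometry $h$ defined near $x$ put $|h|=d(v,hv)$. This number is independent of the frame $v$ at $x$, so $|\sigma h\sigma^{-1}|=|h|$.

Let $v'$ be the parallel transport of $v$ to $y$, and write $\sigma_yv'=v'a'$. Then $v=\Psi_{v'}(w,1)$ with $|w|\leq4$, and $\sigma_yv=\Psi_{v'}(a'w,a')$. By Lemma \ref{frames}, $|\sigma_y|\leq\eta$.

Let $h$ be an $X$-preserving isometry $B(x,s)\to B(h(x),s)$, with $19\leq s\leq20$ and $|h|\leq\eta$. Since $\sigma$ preserves the balls centered at $x$, the map $h^{-1}\sigma^i h\sigma^{-i}$ is defined on $B(x,s-2|h|)$ for every $i$. If $hv=\Psi_v(w,U)$, then $\sigma h\sigma^{-1}v=\Psi_v(aw,aUa^{-1})$. Hence
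$$|h^{-1}\sigma h\sigma^{-1}|=d(hv,\sigma h\sigma^{-1}v)\leq E\big(\theta|w|+2\theta\|U-1\|\big)\leq2E^2\theta|h|\leq\tfrac12|h| .$$
Define $h_0=\sigma_y|_{B(x,20)}$ and $h_{j+1}=h_j^{-1}\sigma h_j\sigma^{-1}$. Then $|h_j|\leq2^{-j}\eta$. The total loss of radius is at most $4\eta<1$, so all the $h_j$ are defined on $B(x,19)$. They converge to the identity, so $h_j=\id$ for large $j$ by Remark \ref{discrete}.

We claim that $h_{j+2}=\id$ implies $h_{j+1}=\id$, for every $j\geq0$. Put $h=h_j$ and $c_i=h^{-1}\sigma^ih\sigma^{-i}$. Then
$$|c_i|\leq2\eta,\qquad c_{i+1}=c_1\circ\sigma c_i\sigma^{-1}\ \text{ on }B(x,17).$$
By assumption $c:=c_1=h_{j+1}$ commutes with $\sigma$, so $c_i=c^i$ on $B(x,17)$ by induction. As $\sigma$ has finite order, so does $c$.

By (\ref{convex}), the function $\max_id(c^ix,\cdot)^2$ has a unique minimum point $p$. It is fixed by $c$, and $d(p,x)\leq2\eta$. Let $v''$ be the parallel transport of $v$ to $p$. Then $d(v'',c^iv'')\leq6\eta$, so Lemma \ref{frames} gives
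$$\|(d_pc)^i-\id\|\leq6E\eta<1\quad\text{for all }i.$$
Every eigenvalue of $d_pc$ is therefore $1$, and $c=\id$. This proves the claim.

Descending induction gives $h_1=\id$, which is the assertion of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gap}]
For $p\in B(o,2)$, let $\mathcal A(p)$ be the set of rotations $\sigma_y$, $y\in Y_0$, which fix $p$. Let $V(p)\subset T_pM$ be the space of vectors fixed by all their differentials. We will show:
\begin{equation}\label{descent}
\text{if }p\in B(o,1),\text{ there is }p'\text{ with }d(p,p')\leq4r\text{ and }\dim V(p')<\dim V(p).
\end{equation}
Since $4(n+1)r<1$, this can be applied $n+1$ times starting from $o$, which is absurd.

By Lemma \ref{commute}, the differentials at $p$ of the elements of $\mathcal A(p)$ generate an abelian group. Decompose $V(p)^\perp=W_1\oplus\dots\oplus W_l$ orthogonally into irreducible real representations (possibly $l=0$). On each $W_i$, an element of this group either is the identity or has no non-zero fixed vector.

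Choose $\xi_i\in W_i$ of length $4r$, and put $\xi=\sum\xi_i$. Then $|\xi|\leq4\sqrt n\,r\leq\frac15$. Choose $y\in Y$ with $d(y,\exp_p\xi)\leq r$. Then $y\in Y_0$, and $w=\exp_p^{-1}y$ satisfies $|w-\xi|\leq2r$. So $w$ has a non-zero component in every $W_i$, and its component in $V(p)$ has length at most $2r$.

The rotation $\sigma_y$ does not fix $p$. Otherwise it would belong to $\mathcal A(p)$, and $d_p\sigma_y$ would fix $w$. It would then be the identity on every $W_i$ and on $V(p)$, giving $\sigma_y=\id$.

Let $F$ be the common fixed set of $\mathcal A(p)$ in $B(p,3)$. It is a relatively closed, convex, totally geodesic submanifold with $T_pF=V(p)$. By (\ref{convex}), the function $f=\frac12d(y,\cdot)^2$ has a unique minimum point $p'$ on $F$. By Lemma \ref{commute}, $\sigma_y$ preserves $F\cap\bar B(y,d(y,p))$, so it fixes $p'$. Along the unit speed geodesic from $p$ to $p'$ we have $f'(0)\geq-2r$ and $f''\geq\frac12$, and $f'$ vanishes at the end point. Hence $d(p,p')\leq4r$.

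Finally $\mathcal A(p')\supset\mathcal A(p)\cup\{\sigma_y\}$. So $V(p')$ is a subspace of $T_{p'}F$ which does not contain the vector $\exp_{p'}^{-1}p\in T_{p'}F$. This proves (\ref{descent}).
\end{proof}

\subsection{Chains of finite linear groups}

For a finite group $G$, let $\ell(G)$ be the largest number of strict inclusions in a chain of subgroups, and let $s(G)$ be the largest order of a solvable subgroup.

\begin{lm}\label{solv}
There is a universal constant $c_0$ such that $\ell(G)\leq c_0\log_2s(G)$ for every finite group $G$.
\end{lm}
\begin{proof}
We first check, using the classification of finite simple groups, that for a suitable $c_0$ every finite simple group $S$ has a Sylow subgroup $\Sigma$ with $\ell(S)\leq c_0\log_2|\Sigma|$.
\begin{itemize}
\item For cyclic groups this is clear.
\item For groups of Lie type, the order formulas give $|S|\leq|\Sigma|^3$ in the defining characteristic, and $\ell(S)\leq\log_2|S|$.
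\item For the alternating group of degree $q$, one has $\ell(S)<3q/2$ by \cite{CST}, and a Sylow $2$-subgroup has order at least $2^{\lfloor q/2\rfloor-1}$.
\end{itemize}
Only finitely many groups remain.

We now argue by induction on $|G|$. Let $N\simeq S^j$ be a minimal normal subgroup. A strict inclusion of subgroups of $G$ remains strict either after intersection with $N$ or in $G/N$, so $\ell(G)\leq\ell(N)+\ell(G/N)$. For the same reason $\ell(N)\leq j\ell(S)$. Thus $\ell(N)\leq c_0\log_2|\Sigma|$ for some Sylow subgroup $\Sigma$ of $N$.

Let $H/N\subset G/N$ be solvable of order $s(G/N)$. The Frattini argument gives $H=N\cdot N_H(\Sigma)$. Choose a subgroup $J\subset N_H(\Sigma)$ which is minimal with $JN=H$. By minimality, $J\cap N$ lies in every maximal subgroup of $J$, so it is nilpotent. Therefore $J$ and $J\Sigma$ are solvable, and $s(G)\geq|J\Sigma|\geq s(G/N)|\Sigma|$. This completes the induction.
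\end{proof}

\begin{pr}\label{length}
Let $0<\theta\leq1$, and let $G\subset\O(n)$ be a subgroup such that $\|a-1\|>\theta$ for all $a\in G\setminus\{1\}$. Then $G$ is finite and $\ell(G)\leq c_0\,n\log_2(72/\theta)$.
\end{pr}
\begin{proof}
A volume count in the space of matrices gives $|G|\leq(3/\theta)^{n^2}$. An abelian subgroup of $G$ is unitarily diagonalizable. Dividing the unit circle into at most $8/\theta$ arcs of length at most $\theta$, we see that its order is at most $(8/\theta)^n$.

By Dornhoff's theorem \cite{Do}, a finite solvable subgroup of $\mathrm{GL}(n,\C)$ has an abelian normal subgroup of index at most $2^{4n/3}3^{10n/9}\leq9^n$. So $s(G)\leq(72/\theta)^n$, and Lemma \ref{solv} applies.
\end{proof}

\begin{re}
The classification of finite simple groups is used only in Lemma \ref{solv}. If one uses only the volume count, the proof below gives $\hat\rho_n=O(n^2)R$, which already implies the Weak Conjecture.
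\end{re}

\section{Locally homogeneous nets and triples}\label{Appl}

In this section $X$ is an $R$-net, and $\delta=3R$. The balls $U_x=B(x,\delta/2)$, $x\in X$, cover the connected manifold $M$. Hence any two points of $X$ are joined by a finite sequence in $X$ with steps shorter than $\delta$. Note also that a $t$-isomorphism is determined by its germ over any point of its domain.

\subsection{An extension criterion}

The following is the version for triples of the criteria in \cite{DDSG,DLS}.

\begin{pr}\label{criterion}
Let $t\geq\delta$, and suppose that every $t$-isomorphism extends to a $(t+\delta)$-isomorphism. Then the automorphism group of the pulled back data on the universal cover $\tilde M$ has at most $N(t)$ orbits in $\tilde X$.
\end{pr}
\begin{proof}
Call a germ over $p\in U_x$ admissible if it is the germ of a $t$-isomorphism with source $x$. This notion does not depend on $x$. Indeed, if also $p\in U_{x'}$, then $B(x',t)\subset B(x,t+\delta)$, and the extension restricts to a $t$-isomorphism with source $x'$. Over $U_x$, the space of admissible germs is a disjoint union of copies of $U_x$, so it is a covering space of $M$.

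Let $\tilde x,\tilde y\in\tilde X$ lie over $t$-isomorphic points $x,y$. The pull-back of this covering to $\tilde M$ has a section whose value at $\tilde x$ is the germ of a $t$-isomorphism from $x$ to $y$. This section defines a local isometry $F:\tilde M\to M$ with $F^{-1}(X)=\tilde X$, covered by a connection preserving bundle map. The lift $\tilde F:\tilde M\to\tilde M$ with $\tilde F(\tilde x)=\tilde y$ is a local isometry of a complete, simply connected manifold, so it is an isometry. Together with the lifted bundle map, it is the required automorphism.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $\rho=CD(1+\kappa D)$, $r=k\delta$, $u=20nr\leq60D$ and $t_0=30u$. For large $C$, the curvature hypothesis of Theorem \ref{Gap} holds, and $t_0+k\delta\leq\rho$. The function $N$ is non-decreasing, and it is at most $k$ on $(0,\rho]$.

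{\it Step 1: every $t_0$-isomorphism class is $r$-dense.}
There is $t\in[t_0,t_0+(k-1)\delta]$ with $N(t)=N(t+\delta)$. Then $t$-isomorphic points are $(t+\delta)$-isomorphic. So, if one point of a $t$-class is at distance less than $\delta$ from a second $t$-class, the same holds for all points of the first class. This relation defines a connected graph on the set of $t$-classes, which has at most $k$ elements. Hence every point of $M$ is within $R+(k-1)\delta\leq r$ of every $t$-class. Each $t_0$-class contains a $t$-class.

{\it Step 2: the stabilizer chains are short.}
The groups $S_x(t_0)$ at the points of one $t_0$-class are conjugate by linear isometries. Applying Theorem \ref{Gap} to each class, and then Proposition \ref{length}, we obtain
$$\ell(S_x(t_0))\leq\ell_0:=C_2\,n(1+\kappa D)\quad\text{for all }x\in X,$$
with $C_2$ universal.

Let $H_x(t)$ be the group of $t$-isomorphisms from $x$ to itself. By restriction, these groups form a decreasing chain for $t\geq t_0$. Their images in $S_x(t_0)$ decrease strictly at most $\ell_0$ times.

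Fix a point in the fiber $P_x$. The kernel of $H_x(t)\to S_x(t)$ is the centralizer in $K$ of the holonomy group of $A$ over $B(x,t)$. It is thus determined by the unital $*$-subalgebra $\mathcal B_t\subset M_m(\C)$ spanned by this holonomy group, and $\mathcal B_t$ increases with $t$. For $\mathcal B\simeq\bigoplus_iM_{d_i}(\C)$ put $\nu(\mathcal B)=\sum_i(2d_i-1)$. A unital inclusion $\mathcal B\subset\mathcal B'$ with multiplicities $\mu_{ji}$ gives
$$\nu(\mathcal B')=\sum_j\Big(2\sum_i\mu_{ji}d_i-1\Big)\geq\sum_{i,j}\mu_{ji}(2d_i-1)\geq\nu(\mathcal B).$$
Equality holds only if $(\mu_{ji})$ is a permutation matrix, that is, if $\mathcal B=\mathcal B'$. So the kernels decrease strictly at most $2m$ times, and the chain $H_x(t)$ does so at most $\ell_0+2m$ times.

{\it Step 3: stabilization.}
Choose a representative in each $\rho$-class, and put $t_j=t_0+j\delta$. Among the steps from $t_j$ to $t_{j+1}\leq\rho$, at most $k(1+\ell_0+2m)$ change either $N$ or the group $H_x$ of a representative. If $C$ is large enough, then
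$$t_0+\big(k(1+\ell_0+2m)+1\big)\delta\leq\rho .$$
So there is $t\in[t_0,\rho-\delta]$ such that $N(t)=N(t+\delta)$ and $H_x(t)=H_x(t+\delta)$ for all representatives $x$. By conjugation, the latter equality holds for all $x\in X$.

Let $f$ be a $t$-isomorphism from $x$ to $y$. There is a $(t+\delta)$-isomorphism $f'$ from $x$ to $y$, and $f'^{-1}f\in H_x(t)=H_x(t+\delta)$. Hence $f$ extends to a $(t+\delta)$-isomorphism, and Proposition \ref{criterion} concludes the proof.
\end{proof}

\subsection{Application to Delone sets}

\begin{proof}[Proof of Corollary \ref{Delone}]
Apply Theorem \ref{Main} with $M=\R^n$ and $\kappa=m=0$. The symmetry group of $X$ has at most $k$ orbits in $X$, so it is cocompact. It is discrete, because $X$ is discrete and spans $\R^n$ affinely. The lower bound for $\hat\rho_n$ is the theorem of \cite{Ba}.
\end{proof}

\begin{ex}\label{Sharp}
The following layered sets are a variant of the Engel sets used in \cite{Ba}. Let $(e_i)$ be the standard basis of $\R^{n-1}$, with indices taken modulo $n-1$. Put $s_0=-1$, and $s_i=1$ for $i\in\Z\setminus\{0\}$. For $\varepsilon>0$, choose $a_j\in\R^{n-1}$ such that $a_j-a_{j-1}$ equals $\frac\varepsilon4s_ie_i$ when $j=ik$, and vanishes when $k$ does not divide $j$. Then
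$$X=\bigcup_{j\in\Z}\,(a_j+\varepsilon\Z^{n-1})\times\{j\}$$
is an $R$-net with $R=\frac12\sqrt{1+(n-1)\varepsilon^2}$.

A cluster of radius $\rho<(n-1)k/2$ involves at most $n-1$ consecutive non-zero increments, and these have distinct directions. Using signed permutations of the coordinates, we see that its congruence class depends only on the height of its center modulo $k$. So there are at most $k$ classes.

On the other hand, modulo $\varepsilon\Z^{n-1}$ the increment $-\frac\varepsilon4e_0$ occurs exactly once. So every translation preserving $X$ is horizontal, and by Bieberbach's theorem no crystallographic group preserves $X$. Letting $\varepsilon\to0$, the ratio $\rho/R$ can be made arbitrarily close to $(n-1)k$.
\end{ex}

\section{Locally homogeneous graphs}\label{GraphSect}

Suppose that Theorem \ref{Graphs} fails for some $d$, and take a sequence of counterexamples $(X,L)$ with $L\to\infty$. We omit the index of the sequence. Limits and the symbols $O(\cdot)$, $o(\cdot)$ refer to a fixed non-principal ultrafilter. In this section balls are closed.

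\subsection{A canonical partition}

For $t\leq L$, let $v(t)$ be the number of vertices in a ball of radius $t$. The non-negative numbers $\log_2(v(2^{l+1})/v(2^l))$, where $l\geq 0$ and $2^{l+1}\leq L$, have sum at most $d\log_2L$. By the Hardy-Littlewood inequality on $\Z$, their centered maximal function exceeds $20d$ for at most $\frac3{20}\log_2L$ values of $l$. Hence there is a power of two $r\in[L^{1/4},L^{1/2}]$ such that
\begin{equation}\label{doubling}
v(2^jr)\leq2^{60dj}\,v(2^{-j}r)\qquad\text{for }1\leq j\leq\tfrac14\log_2L .
\end{equation}
From now on, the distance $d(\cdot,\cdot)$ on the vertex set is the graph distance divided by $r$.

A {\it symmetry of radius $t$ at $x$} is a distance preserving bijection $f:B(x,t)\to B(f(x),t)$. By hypothesis, any vertex can be mapped to any other by a symmetry of radius $\sqrt L/2$.

As in \cite{Gr}, (\ref{doubling}) implies that the pointed limit $(Z,o)$ of $(X,o)$ is a proper geodesic space of finite Hausdorff dimension. It is homogeneous, and independent of the base vertices. By the theorem of Montgomery and Zippin \cite[\S6.3]{MZ}, its isometry group $G$ is a Lie group. Since $G$ has compact stabilizers, it preserves a Riemannian metric on the connected manifold $Z$. So an element which fixes a ball pointwise is trivial. We can therefore fix $a\in(0,\frac14)$ such that no non-trivial subgroup of $G$ moves all points of $B(o,1)$ by at most $a$.

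Put $\tau=L^{1/8}$. A symmetry $q$ of radius $\tau$ at $x$ will be called {\it negligible at $x$} if all its powers $q^l$, $l\in\Z$, are defined on $B(x,1)$ and move its points by at most $a$. These powers are then defined on $B(x,\tau-1)$. Their limits form a subgroup of $G$, which must be trivial. So there is $\varepsilon=o(1)$ such that
\begin{equation}\label{negl}
q\text{ negligible at }x\ \Longrightarrow\ d(q^lz,z)\leq\varepsilon\ \text{ for all }z\in B(x,20),\ l\in\Z .
\end{equation}

Let $\sim$ be the equivalence relation generated by $x\sim qx$, for $q$ negligible at $x$. Its classes will be called {\it blocks}.

\begin{lm}\label{trap}
The blocks have diameter $o(1)$.
\end{lm}
\begin{proof}
Otherwise we may assume that the block of $o$ is not contained in $B(o,b)$, for a fixed $b\in(0,1)$. Let $Q$ be the set of all powers of symmetries which are negligible at some point of $B(o,2)$. Let $O_l$ be the set of images of $o$ under words in $Q$ of length at most $l$. For $0<s\leq b$, let $l_s$ be the least $l$ with $O_l\not\subset B(o,s)$. By (\ref{negl}), $O_{l_s}\subset B(o,s+\varepsilon)$.

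{\it Claim: if $1\leq k\leq l\leq l_b$ and $l=O(k)$, then $O_l$ lies in an $o(1)$-neighborhood of $O_k$.}

Fix $\beta\in(0,1)$, and let $U_j$ be the $\beta$-neighborhood of $O_j$. Put
$$\psi=\frac1k\sum_{j=0}^{k-1}1_{U_j},\qquad\phi(z)=\frac1{v(r)}\sum_{y}\psi(y)\,(\beta-d(z,y))_+ .$$
Since $\psi=1$ on $B(o,\beta)$, (\ref{doubling}) shows that $\phi(o)$ is bounded below by a positive constant.

Let $q\in Q$. Since $q^{\pm1}U_j\subset U_{j+1}$ for $j<k$, we have $|\psi\circ q-\psi|\leq1/k$ on $B(o,3)$. Therefore, again by (\ref{doubling}), the function
$$\Delta(z)=\phi(qz)-\phi(z)=\frac1{v(r)}\sum_y\big(\psi(qy)-\psi(y)\big)(\beta-d(z,y))_+$$
is $O(1/k)$-Lipschitz on $B(o,2)$. For $z\in B(o,1)$, (\ref{negl}) then gives $\Delta(q^jz)=\Delta(z)+O(\varepsilon/k)$, uniformly in $j$. The sums $\sum_{j=0}^{J-1}\Delta(q^jz)=\phi(q^Jz)-\phi(z)$ are bounded as $J\to\infty$, so $\Delta(z)=O(\varepsilon/k)$.

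For $z\in O_l$ we obtain $\phi(z)=\phi(o)+O(l\varepsilon/k)>0$, hence $d(z,O_k)\leq2\beta$. As $\beta$ was arbitrary, the claim is proved.

Let $s\leq b/2$. The claim shows first that $l_b/l_s\to\infty$. So the limits of words of length $O(l_s)$ form a subgroup of $G$; let $H_s$ be its closure. The claim then shows that $\sup_{h\in H_s}d(ho,o)=s$. Thus $(H_s)_{0<s\leq b/2}$ is an uncountable, strictly increasing chain of closed subgroups of the compact Lie group $H_{b/2}$. This is impossible, because nested closed subgroups with the same dimension and the same number of components coincide.
\end{proof}

Negligibility is preserved by conjugation. So, by Lemma \ref{trap}, a symmetry of radius $t$ at $x$ maps each block which meets $B(x,t-\tau-2)$ onto a block. The induced maps have a unique continuation property.

\begin{lm}\label{UC}
For a symmetry $f$ of radius $t\geq2\tau$ at $x$, the following conditions are equivalent:
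\begin{enumerate}
\item $f|_{B(x,\tau)}$ is negligible at $x$.
\item $f(z)\sim z$ for all $z\in B(x,t-\tau)$.
\item $f(z)\sim z$ for all $z\in B(x,2)$.
\end{enumerate}
\end{lm}
\begin{proof}
By (\ref{negl}), if $f$ is negligible at a vertex of $B(x,t-\tau)$, then it is negligible at its neighbors in this ball. So (1) implies (2), which implies (3). If (3) holds, then $f$ permutes the points of each block which meets $B(x,1)$. These blocks have diameter less than $a$, which gives (1).
\end{proof}

\subsection{The structure theorem}

\begin{proof}[Proof of Theorem \ref{Graphs}]
Put $T_0=L^{1/4}$. For $t\geq T_0$, let $S(t)$ be the permutation group induced on the blocks meeting $B(o,2)$ by the symmetries of radius $t$ which fix $o$. These groups decrease with $t$.

By (\ref{doubling}), $B(o,1)$ has an $(a/2)$-dense subset with $O(1)$ elements. A symmetry which fixes $o$ and this subset pointwise is negligible, so it is trivial in $S(t)$ by Lemma \ref{UC}. Hence $|S(T_0)|\leq L^{O(1)}$, and there is $T\geq T_0$ with
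$$T=T_0+O(\log L),\qquad T+1\leq\sqrt L/2,\qquad S(T)=S(T+1).$$

By a {\it germ at $x$} we mean the map induced on the blocks meeting $B(x,2)$ by a symmetry of radius $T$ at $x$. Germs can be inverted. By Lemma \ref{UC}, a germ determines the induced map on all blocks meeting $B(x,T/2)$. Since $S(T)=S(T+1)$, and since symmetries of radius $T+1$ exist between any two vertices, every germ is induced by a symmetry of radius $T+1$.

So a germ at $x$ determines, by restriction, a germ at every $x'\in B(x,1)$. It can therefore be continued along any sequence of vertices with steps at most $1$. Suppose that the sequence stays in $B(x,T/4)$, and that the initial germ is induced by $f$. Then induction and Lemma \ref{UC} show that all the germs along the sequence are induced by $f$.

Let $Y$ be the quotient graph, in which two distinct blocks are adjacent when an edge of $X$ joins them. Points of adjacent blocks are at distance $o(1)$, so germs can be continued along paths of $Y$. Continuation of a germ maps the paths starting at a block bijectively onto the paths starting at its image, the inverse being given by the inverse germ. By the previous paragraph, continuation along a closed path with at most $T_0/4$ edges gives back the initial germ, and the image path is closed.

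Attach a disc to $Y$ along each such closed path, and let $\tilde Y$ be the $1$-skeleton of the universal cover of the resulting complex. The above bijections of paths induce automorphisms of $\tilde Y$. Since germs exist between any two blocks, $\tilde Y$ is vertex-transitive.

The covering $\tilde Y\to Y$ is injective on combinatorial balls of radius $j=\lfloor T_0/8\rfloor$. The blocks of such a ball lie in a combinatorial ball of $X$ of radius $(j+1)r\leq L$. So the balls of radius $j$ in $\tilde Y$ have at most $L^d\leq j^{5d}$ vertices. By the pigeonhole principle, there is $j'\geq\sqrt j$ for which the ratio of the volumes of the balls of radii $3j'$ and $j'$ is bounded in terms of $d$.

Tessera and Tointon \cite{TT} proved that a connected, locally finite, vertex-transitive graph has polynomial growth whenever this ratio is at most $\Lambda$ for one radius $j'\geq j_0(\Lambda)$. Hence $\tilde Y$ has polynomial growth, and so does $Y$. By Lemma \ref{trap}, the blocks have combinatorial diameter at most $r\leq\sqrt L$. In particular they have bounded cardinality, so $X$ has polynomial growth as well. Thus our graphs satisfy the conclusion of the theorem, a contradiction.
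\end{proof}

\end{document}
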